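\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[left=2.3cm,right=2.3cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\Pic{\mathrm{Pic}}
\newcommand\Cl{\mathrm{Cl}}
\newcommand\Bl{\mathrm{Bl}}
\newcommand\PP{\mathbb P}
\newcommand\ZZ{\mathbb Z}
\newcommand\OO{\mathcal O}

\title[Unbounded negativity on self-products of curves]{Unbounded negativity on self-products\\ of curves of fixed genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for smooth complex projective curves $C$, the self-intersection of an irreducible curve on $C\times C$ cannot be bounded from below in terms of the genus of $C$. For every prime $N\equiv 1 \pmod 3$ we construct a curve of genus $1297$ whose self-product contains an irreducible curve of self-intersection at most $-N/6^6$.
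\end{abstract}
\maketitle

\section*{Introduction}

Curves of negative self-intersection govern much of the geometry of a projective surface $X$, but little is known about how negative they can be. Let $b(X)\in[0,\infty]$ be the smallest value such that $\Gamma^2\geq -b(X)$ for every irreducible curve $\Gamma\subset X$. The \textit{bounded negativity conjecture}, which goes back to Enriques, predicts that $b(X)$ is finite for every smooth complex projective surface; see \cite{B12,B13}.

The classical test case is the self-product of a curve $C$ of genus $g\geq 2$. If $C$ is defined over $\mathbb F_q$, the graph of the $n$-th power of Frobenius has self-intersection $q^n(2-2g)$, so the conjecture fails in positive characteristic (\cite[Exercise V.1.10]{Har77}). Over $\mathbb C$ every non-constant endomorphism of $C$ is an automorphism, and its graph has self-intersection $2-2g$. One may then ask whether correspondences can take the place of Frobenius, at least when the curve is allowed to move in its moduli space:
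\begin{center}
\textit{is $b(C\times C)$ bounded by a function of the genus of $C$?}
\end{center}

There are positive results for special classes of curves $\Gamma$. On a smooth surface $X$ of non-negative Kodaira dimension, an irreducible curve of geometric genus $g(\Gamma)$ satisfies
\[
\Gamma^2\geq K_X^2-3c_2(X)+2-2g(\Gamma)
\]
by \cite[Proposition 3.5.3]{B12}. Hence the answer is affirmative for correspondences of bounded genus. See \cite{Hao19} for arbitrary surfaces and \cite{MR24} for the fibres of a fibred threefold. On a smooth compact quaternionic Shimura surface, which like $C\times C$ is uniformized by the bidisk, every Shimura curve satisfies $\Gamma^2\geq -6c_2(X)$ (\cite{B13}; see also \cite{MT15}). Both bounds depend on $X$ only through its Chern numbers. In the other direction, very negative curves are easily produced by blowing up many points or by taking coverings of large degree, as in \cite{B13,Rou17}, but in those constructions the Euler number of the surface grows with the negativity.

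We show that the answer to the question is negative.

\begin{thm}
For every prime $N\equiv 1\pmod 3$ there exist a smooth complex projective curve $C$ of genus $1297$ and an irreducible curve $\Gamma\subset C\times C$ such that
\[
\Gamma^2\leq -N/6^6 .
\]
The function $C\mapsto b(C\times C)$ is unbounded on curves of genus $g$ for $g=1297$ and for every $g\geq 2593$.
\end{thm}

In particular, the negativity of curves is not bounded on a fixed deformation type of surfaces uniformized by the bidisk. We have not tried to optimize the genus. The curve $C$ depends on $N$, so the theorem does not disprove the bounded negativity conjecture for a single surface. Whether $b(C\times C)$ is finite for each $C$ remains open.

The proof has two parts, which meet on the cubic surface $V=\{x_0^3=x_1x_2x_3\}$. We fix a plane section $F\subset V$ with $j$-invariant $0$ and a suitable point $y\in F$ of order $N$. Blowing up three points of $F$ determined by $y$, we obtain an elliptic surface with a fibre of multiplicity $N$. A birational model of it turns out to have a map of degree $N$ onto a quotient of an abelian surface, totally ramified along $F$. If we blow up a fourth point of $F$, which has to be in a precise position, this map yields a curve of self-intersection at most $-N/3$. In the second part we dominate the resulting surface by a product of curves, through a morphism whose degree does not depend on $N$. Cardano's formula gives an abelian surface $A$ covering $V$ on which all points over $\pm y$ are $6$-torsion, whatever the order of $y$ is. Now let a curve in $A$ be invariant under $A[6]$. Its difference map contracts the graphs of these translations, and therefore lifts to the blow-up of $A[6]$.

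Section 1 contains preliminaries on negative curves and on Halphen surfaces. The very negative curves are constructed in Section 2. In Section 3 we transfer them to $C\times C$ and prove the theorem.

\medskip
\noindent{\bf Notation.} The ground field is $\mathbb C$. A \textit{surface} is a normal projective surface with at worst quotient singularities. Weil divisors on it have rational intersection numbers, and $\rho(X)$ is its Picard number. We write $\ZZ_n$ for the cyclic group of order $n$.

We put $\omega=e^{2\pi i/3}$ and $\theta=1-\omega$. On an elliptic curve $E$ with $j(E)=0$ we let $\ZZ[\omega]$ act so that $\omega$ has derivative $\omega$, and $E[\alpha]$ is the kernel of $\alpha\in\ZZ[\omega]$. Thus $E[\theta]\cong\ZZ_3$ is the fixed locus of $\omega$, the three points of order $2$ form one $\omega$-orbit, and $E[2\theta]=E[2]\oplus E[\theta]$. Every isogeny between two such curves is $\ZZ[\omega]$-linear.

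\section{Negative curves and elliptic fibrations}

We need two ways of passing from one negative curve to another. The first is taken from \cite{B13}. We repeat the proof because our surfaces may be singular.

\begin{lemma}[cf. {\cite[Proposition 5.1]{B13}}]\label{reduced}
Let $D$ be a reduced curve on a surface $X$ with $D^2<0$. Then some irreducible component $\Gamma$ of $D$ satisfies $\Gamma^2\leq D^2/(\rho(X)-1)$.
\end{lemma}

\begin{proof}
Let $M=\sum_{i=1}^k a_i\Gamma_i$ be the negative part of the Zariski decomposition of $D$ (see \cite{Sak84} for normal surfaces). The $\Gamma_i$ are components of $D$, and $0<a_i\leq 1$. Their intersection matrix is negative definite, so $k\leq\rho(X)-1$. The claim follows from $D^2\geq M^2\geq\sum a_i^2\Gamma_i^2\geq\sum\Gamma_i^2$.
\end{proof}

\begin{lemma}\label{pullback}
Let $f\colon X'\to X$ be a surjective morphism of surfaces of degree $d$, and let $\Gamma\subset X$ be an irreducible curve with $\Gamma^2<0$. Then $X'$ contains an irreducible curve $\Gamma'$ with $\Gamma'^2\leq\Gamma^2/d$.
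\end{lemma}

\begin{proof}
Let $\Gamma'$ be an irreducible curve mapping onto $\Gamma$, with degree $k\geq1$. Its multiplicity $m$ in the effective $\mathbb Q$-divisor $f^*\Gamma$ is a ramification index, so $1\leq m\leq d$. We have $m\Gamma'^2\leq f^*\Gamma\cdot\Gamma'=k\Gamma^2\leq\Gamma^2$.
\end{proof}

\subsection{Halphen surfaces}

A section of an elliptic surface with a zero section is \textit{narrow} if it meets the identity component of every fibre. The following facts are classical. See \cite[Proposition 2.2]{CD12} for the existence of the fibration, and \cite[Chapter V]{CoD89} and \cite[Chapter V]{BHPV} for its Jacobian and its multiple fibre.

\begin{proposition}\label{halphen}
Let $Z$ be a smooth rational surface, and let $F\in|-K_Z|$ be a smooth irreducible curve such that $\OO_F(F)$ has finite order $N\geq2$.
\begin{itemize}
\item[a)] The system $|NF|$ defines a relatively minimal elliptic fibration $t\colon Z\to\PP^1$ whose only multiple fibre is $NF=t^*(\infty)$. Its Jacobian $J\to\PP^1$ is a rational elliptic surface. Near each point of $\mathbb A^1$, the choice of a local analytic section of $t$ identifies $Z$ with $J$.
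\item[b)] The fibre $J_\infty$ is smooth. After the base change $1/t=w^N$ and normalization, a neighbourhood of $F$ becomes isomorphic to the pull-back of $J$. The group $\ZZ_N$ acts freely on it, by translations on $J_\infty$, and $J_\infty\to F$ is the \'etale covering defined by $\OO_F(F)$. In particular the pull-back
\[
\pi\colon\Pic^0(F)\longrightarrow\Pic^0(J_\infty)=J_\infty
\]
is an isogeny whose kernel is generated by $\OO_F(F)$.
\item[c)] A divisor $D$ with $D\cdot F=0$ defines, by restriction to the generic fibre, a section $\sigma_D$ of $J$, and $\sigma_D(\infty)=\pi(\OO_F(D))$. Every section is of this form. For a narrow section, $D$ can be chosen orthogonal to all components of all fibres.
\end{itemize}
\end{proposition}

\begin{remark}
In c), the value at $\infty$ is read off from b), and every section comes from a divisor because the Brauer group of $\mathbb C(t)$ is trivial. Near a reducible fibre, a) shows that $D$ is linearly equivalent to the difference of $\sigma_D$ and the zero section, plus a divisor supported on that fibre. Subtracting these vertical divisors from $D$ gives the last assertion.
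\end{remark}

\section{Blow-ups of a toric cubic surface}

Let $V=\{x_0^3=x_1x_2x_3\}\subset\PP^3$. It has three singular points, all of type $A_2$, and exactly three lines $L_i=\{x_0=x_i=0\}$. The plane section
\[
F=V\cap\{x_1+x_2=2x_3\}
\]
avoids the singular points. Writing its affine points as $(\xi:1+\eta:1-\eta:1)$, we see that it is the elliptic curve $\eta^2=1-\xi^3$, with origin the flex $(0:1:-1:0)$. The map $-1$ is induced by the automorphism $x_1\leftrightarrow x_2$ of $V$. The group $F[\theta]$ consists of the three points $F\cap L_i$, and the points of order $2$ are
\[
\epsilon_k=(\omega^k:1:1:1),\qquad k=1,2,3 .
\]

On the minimal resolution $\hat V$ there are two $(-2)$-curves over each singular point, and they meet in one point. We blow up these three points and contract the six resulting $(-3)$-curves. This gives a partial resolution $V^\sharp\to V$.

\begin{definition}
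For distinct points $p_1,\dots,p_k\in F$, we write $W(p_1,\dots,p_k)$ for the blow-up of $V^\sharp$ at these points.
\end{definition}

The points can be moved by Geiser involutions.

\begin{lemma}\label{geiser}
Let $p_1\notin F[\theta]$. Then
\[
W(p_1,p_2,\dots,p_k)\cong W(-p_1,\,p_1+p_2,\dots,\,p_1+p_k),
\]
provided that each of the two lists consists of distinct points.
\end{lemma}

\begin{proof}
No line of $V$ passes through $p_1$, so the projection from $p_1$ is a finite morphism $\Bl_{p_1}V\to\PP^2$ of degree $2$. Its covering involution permutes the singular points, hence lifts to $W(p_1)$. It preserves the strict transform of $F$ and acts on it by $z\mapsto-p_1-z$. By assumption $-p_1-p_j\neq p_1$ for $j\geq 2$. Therefore $W(p_1,p_2,\dots,p_k)\cong W(p_1,-p_1-p_2,\dots,-p_1-p_k)$. Now apply $x_1\leftrightarrow x_2$.
\end{proof}

For the rest of this section $N\equiv1\pmod 3$ is a prime. We write $N=\nu\bar\nu$ in $\ZZ[\omega]$, choose a generator $y$ of $F[\nu]\cong\ZZ_N$, and put
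\begin{equation}\label{points}
q_1=\epsilon_1,\qquad q_2=2y+\epsilon_2,\qquad q_3=2y+\epsilon_3,\qquad p=y+\epsilon_1 .
\end{equation}
Our goal is to find a very negative curve on $W(q_1,q_2,q_3,p)$.

\subsection{The singular fibres}

Let $Z$ be the blow-up of $\hat V$ at $q_1,q_2,q_3$, with exceptional curves $e_1,e_2,e_3$. Let $H$ be the hyperplane class. We keep the names $F$ and $L_i$ for strict transforms, so that $F\sim H-e_1-e_2-e_3\sim-K_Z$.

For a divisor $D$ on $Z$ let $r(D)\in F$ be the sum, in the group law, of a divisor representing $\OO_F(D)$. The group $\Pic(\hat V)$ is generated by the toric boundary, that is, by the $L_i$ and the six $(-2)$-curves. Hence
\begin{equation}\label{periods}
r(\Pic(\hat V))=F[\theta],\qquad r(e_i)=q_i,\qquad r(F)=-4y,\qquad r(\Pic(Z))\subset F[2\theta]\oplus\langle y\rangle .
\end{equation}
In particular $\OO_F(F)$ has order $N$, and Proposition \ref{halphen} applies. (Halphen surfaces obtained by moving the base points of the Hesse pencil by torsion points are studied in \cite{DLPU}.) We put $E=J_\infty$. Since $E\cong F/F[\nu]$, we have $j(E)=0$. The isogeny $\pi\colon F\to E$ kills $y$ and is an isomorphism on $6$-torsion.

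\begin{lemma}\label{sections}
The following hold.
\begin{itemize}
\item[a)] Every section of $J$ takes at $\infty$ a value in $E[2\theta]$, and every narrow section takes a value in $E[2]$.
\item[b)] There is a section of order $3$ whose value at $\infty$ is a non-zero point of $E[\theta]$.
\item[c)] If $m_v$ is the number of components of the fibre of $J$ over $v$, then $\sum_v(m_v-1)=6$.
\end{itemize}
\end{lemma}

\begin{proof}
a) The first claim follows from \eqref{periods} and Proposition \ref{halphen} c). The orthogonal complement of the six $(-2)$-curves in $\Pic(\hat V)$ is $\ZZ H$. These curves are disjoint from $F$, so they lie in fibres. A divisor orthogonal to all fibre components is therefore linearly equivalent to an integral combination of $F$ and the $e_i-e_j$. The map $\pi\circ r$ sends these classes to $E[2]$.

b) The function $x_1/x_2$ shows that $3(L_1-L_2)$ is linearly equivalent to a combination of the six $(-2)$-curves. Moreover $r(L_1-L_2)$ is a non-zero point of $F[\theta]$. Take the section $\sigma_{L_1-L_2}$.

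c) Let $R$ be a component of a reducible fibre of $Z$. Then $R^2=-2$ and $r(R)=0$. The $2$-primary part of $r(R)$ is $\sum(R\cdot e_i)\epsilon_i$, so the three numbers $R\cdot e_i$ have the same parity. The form on $F^\perp$ is negative semidefinite with radical $\ZZ F$. Thus $|R\cdot(e_i-e_j)|\leq2$ for $i\neq j$, with equality only if $R\sim\pm(e_i-e_j)+kF$ for some integer $k$. The parity condition excludes this case, so $R\cdot(e_i-e_j)=0$. The fibre components therefore span a subspace of $\Pic(Z)_{\mathbb Q}\cong\mathbb Q^{10}$ orthogonal to $F$, $e_1-e_2$ and $e_2-e_3$. This subspace contains $F$ and the six $(-2)$-curves, so its dimension is $7$. By Zariski's lemma and Proposition \ref{halphen}, its dimension is also $1+\sum(m_v-1)$.
\end{proof}

\begin{proposition}\label{typeIV}
The surface $J$ has an equation $Y^2+(t-t_1)(t-t_2)(t-t_3)\,Y=X^3$ with distinct $t_1,t_2,t_3$. In particular $Z$ has exactly three reducible fibres, all of type $\mathrm{IV}$.
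\end{proposition}

\begin{proof}
The section of Lemma \ref{sections} b) is disjoint from the zero section. Moving it to $(0,0)$ and its flex tangent to $Y=0$, we obtain a global minimal equation
\[
Y^2+a_1(t)XY+a_3(t)Y=X^3,\qquad \deg a_i\leq i .
\]
Since $J_\infty$ is smooth, $a_3$ has degree $3$. After rescaling, $a_3=\ell_1\ell_2\ell_3$ with $\ell_i=t-t_i$. In the coordinates $\lambda=X/t^2$ and $\mu=Y/t^3$, the curve $E$ is $\mu^2+\alpha\lambda\mu+\mu=\lambda^3$, where $a_1=\alpha t+c$. The automorphism $\omega$ of $E$ fixes the origin and $\pm(0,0)$, which support the divisors of $\lambda$ and $\mu$. So it multiplies $\lambda$ and $\mu$ by constants. The equation forces the constant for $\mu$ to be $1$, and then $\alpha=0$. Hence
\[
a_1=c,\qquad E\colon\ \mu(\mu+1)=\lambda^3,\qquad \omega(\lambda,\mu)=(\omega\lambda,\mu).
\]

The discriminant is $a_3^3(c^3-27a_3)$. If $c\neq0$, a root of $a_3$ of multiplicity $m$ gives a fibre of type $\mathrm I_{3m}$. If $c=0$, a simple root gives type $\mathrm{IV}$, a double root gives type $\mathrm{IV}^*$, and a triple root contradicts minimality. In both cases Lemma \ref{sections} c) shows that the $t_i$ are distinct and that all other fibres are irreducible.

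Suppose that $c\neq0$. The line
\begin{equation}\label{line}
c\lambda=(t_1-t_2)\mu+t_3-t_2
\end{equation}
meets $E$ in three affine points $Q_1,Q_2,Q_3$, counted with multiplicity, and their sum is zero. Let $(\lambda,\mu)$ be one of them. Then $\lambda\neq0$, since otherwise $\mu\in\{0,-1\}$ and $t_3\in\{t_2,t_1\}$. Put $Y'=Y+cX+a_3$, so that the equation of $J$ reads $YY'=X^3$. Equation \eqref{line} says that $\mu\ell_1+c\lambda+\ell_3=(\mu+1)\ell_2$. Therefore
\[
X=\lambda\,\ell_1\ell_2,\qquad Y=\mu\,\ell_1^2\ell_2,\qquad Y'=(\mu+1)\,\ell_1\ell_2^2
\]
is a section of $J$ with value $(\lambda,\mu)$ at $\infty$. Near the singular point of the Weierstrass model over $t_i$, the functions $X,Y,Y'$ are local coordinates of the ambient space. The fibre component met by a section is determined by their vanishing orders along it. These orders are the same for our three sections, so the differences of the sections are narrow.

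By Lemma \ref{sections} a) we can write $Q_k=\tau+\epsilon'_k$, with $\tau\in E[\theta]$ independent of $k$ and $\epsilon'_k\in E[2]$. We have $\epsilon_k'\neq0$ because $\lambda\neq0$, and $\epsilon'_1+\epsilon'_2+\epsilon'_3=0$. So the $\epsilon'_k$ are the three points of order $2$, and the $Q_k$ form an $\omega$-orbit. They then have the same coordinate $\mu$ and different coordinates $\lambda$, which contradicts \eqref{line}. Hence $c=0$.
\end{proof}

The three $A_2$-configurations of $\hat V$ are disjoint, so there is one in each fibre of type $\mathrm{IV}$. The two curves of such a configuration meet at the triple point of the fibre. Let $\bar Z$ be obtained from $Z$ by blowing up the three triple points and contracting the nine resulting $(-3)$-curves. Six of these are the curves contracted in the definition of $V^\sharp$. Hence there is a birational morphism
\begin{equation}\label{contraction}
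W(q_1,q_2,q_3,p)\longrightarrow\Bl_p\bar Z .
\end{equation}
Note that $Z$ and $\bar Z$ are isomorphic near $F$.

\subsection{A covering of degree $N$}

Let $B$ be the smooth genus one curve $s^3=(t-t_1)(t-t_2)(t-t_3)$, on which $\ZZ_3$ acts by $s\mapsto\omega s$. We take a fixed point as origin, so that $j(B)=0$ and the action is multiplication by $\omega$. The points over $t=\infty$ are $\omega^j\beta$, for $j=0,1,2$, where $\beta$ is the point with $s/t=1$. Let $S$ be the normalization of $\bar Z\times_{\PP^1}B$. Then $\bar Z=S/\ZZ_3$. Let $F_j\subset S$ be the reduced fibre over $\omega^j\beta$. It maps isomorphically onto $F$.

\begin{lemma}\label{cover}
The surface $S$ is smooth, and $S\to\bar Z$ is \'etale outside finitely many points. There is a finite morphism
\[
\Psi=(z_1,z_2)\colon S\longrightarrow B\times B
\]
of degree $N$, where $z_2$ is the projection to $B$, which is equivariant for the diagonal action of $\ZZ_3$. It is totally ramified along $F_0,F_1,F_2$ and \'etale elsewhere. It maps $F_j$ isomorphically onto $B\times\{\omega^j\beta\}$.
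\end{lemma}

\begin{proof}
The substitution $X=\lambda s^2$, $Y=\mu s^3$ identifies $J$ birationally with $(E\times B)/\ZZ_3$, where $\ZZ_3$ acts by $(\omega,\omega)$. This is Kodaira's model for fibres of type $\mathrm{IV}$: the quotient is obtained from $J$ by blowing up the triple points and contracting the nine $(-3)$-curves. By Proposition \ref{halphen} a), the fibration $S\to B$ is locally isomorphic to $E\times B\to B$ away from the points $\omega^j\beta$, equivariantly so near the fixed points of $\ZZ_3$ on $B$. By Proposition \ref{halphen} b), a neighbourhood of $F_j$ is the quotient of $E\times\{|w|<\varepsilon\}$ by
\[
(z,w)\longmapsto(z+\tau_j,\ e^{2\pi i/N}w),
\]
where $\tau_j\in E$ has order $N$. This proves the first assertion.

The generic fibre of $S\to B$ is a torsor under the constant curve $E$. By the local descriptions, $E$ acts regularly on $S$. The action is free outside the $F_j$, and the stabilizer along $F_j$ is $T_j=\langle\tau_j\rangle$. The group $\ZZ_3$ normalizes this action through multiplication by $\omega$, so $T_j=\omega^jT_0$. Since $E/T_0\cong F$ has $j$-invariant $0$, the subgroup $T_0$ is stable under $\omega$. Thus all $T_j$ equal one group $T$.

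The quotient $S\to S/T$ has the stated ramification, and $S/T\to B$ is a principal bundle under $E/T$. Being projective, $S/T$ is an abelian surface (\cite[V.5]{BHPV}). The group $\ZZ_3$ acts on it with a fixed point over the origin of $B$, where the tangent action is the scalar $\omega$. We take this point as origin. The surjection $H_1(S/T,\ZZ)\to H_1(B,\ZZ)$ of free $\ZZ[\omega]$-modules splits. This gives an equivariant isomorphism $S/T\cong B\times B$ over $B$.
\end{proof}

The next lemma explains the choice of $p$ in \eqref{points}. Let $p_j\in F_j$ be the point over $p$.

\begin{lemma}\label{position}
The origin of $B$ and the map $\Psi$ can be chosen so that $\beta$ has order $2$ and $\Psi(p_j)=(\omega^j\beta,\omega^j\beta)$.
\end{lemma}

\begin{proof}
An isomorphism of elliptic curves $B\to E$ is $\ZZ_3$-equivariant, so its graph descends to a section of $J$. The value of this section at $\infty$ is the image of $\beta$. By Lemma \ref{sections} a) we get $\beta\in B[2\theta]$. Since $\beta\notin B[\theta]$, we can move the origin within $B[\theta]$ so that $\beta$ has order $2$.

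Write $\Psi(p_0)=(a,\beta)$. We claim that $a\in B[2\theta]$. Granting this, $a=\tau+\alpha\beta$ with $\tau\in B[\theta]$ and $\alpha\in\ZZ[\omega]$. It then suffices to replace $z_1$ by $z_1-\tau+(1-\alpha)z_2$.

Let $\psi\colon\bar Z\to(B\times B)/\ZZ_3$ be the morphism of degree $N$ induced by $\Psi$. The graphs $\{z_1=0\}$ and $\{z_1=z_2\}$ descend to curves $G_0,G_1$ in the quotient, with $G_i^2=0$ and $G_0\cdot G_1=1/3$. The Weil divisors $D_i=\psi^*G_i$ satisfy
\begin{equation}\label{Di}
D_0^2=D_1^2=0,\qquad D_0\cdot D_1=N/3,\qquad D_i\cdot F=1 .
\end{equation}
The map $r$ is defined on $\Cl(\bar Z)$ as well, and it still takes values in $F[2\theta]\oplus\langle y\rangle$. Under $F\cong B\times\{\beta\}$, the points $r(D_0)$ and $r(D_1)$ correspond to $(0,\beta)$ and $(\beta,\beta)$. Define $n(D)\in\mathbb F_N$ by the condition $r(D)\in n(D)\,y+F[2\theta]$. Then $n(D_0)=n(D_1)=:m$. Since $p=y+\epsilon_1$, the claim is equivalent to $m=1$.

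We compute in $\Lambda=\Cl(\bar Z)\otimes\mathbb F_N$. Intersection numbers on $\bar Z$ lie in $\frac13\ZZ$, so they induce a bilinear form on $\Lambda$. Each exceptional curve $M$ over a triple point satisfies $3M\sim NF$ on $\bar Z$. Moreover $3L_i\sim F+e_1+e_2+e_3$ modulo these curves. Hence $F,e_1,e_2,e_3$ generate $\Lambda$. On $Z$, the curve $e_i$ is disjoint from two components of each fibre of type $\mathrm{IV}$, so it has intersection number $N$ with the third. Contracting these third components, which have become $(-3)$-curves, gives on $\bar Z$
\[
F^2=0,\qquad F\cdot e_i=1,\qquad e_i\cdot e_j=N^2-\delta_{ij}.
\]
The determinant of this Gram matrix is $-3$ modulo $N$. So $\Lambda$ has dimension $4$ and its form is non-degenerate. We have $n(F)=-4$, $n(e_1)=0$ and $n(e_2)=n(e_3)=2$. Therefore
\[
n(D)=\gamma\cdot D,\qquad\text{where }\gamma=-2(e_2+e_3)\in\Lambda .
\]

The classes $D_0,D_1$ are independent in $\Lambda$. Otherwise they would be equal, as $D_i\cdot F=1$, and $(D_1-D_0)^2=-2N/3$ would lie in $\frac{N^2}3\ZZ$. By \eqref{Di} they span a totally isotropic plane, which is therefore its own orthogonal complement. The class $\gamma-mF$ is orthogonal to $D_0$ and $D_1$, so it lies in this plane. Consequently
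\[
0=(\gamma-mF)^2=-8+8m\qquad\text{in }\mathbb F_N ,
\]
and $m=1$.
\end{proof}

\subsection{A very negative curve}

We use a classical Pad\'e-type construction of a rational function with three critical points.

\begin{lemma}\label{pade}
There is a rational function $\phi$ of degree $(3N-1)/2$ such that $\phi(\omega x)=\omega\phi(x)$ and $\phi-1$ vanishes to order at least $N$ at $x=1$.
\end{lemma}

\begin{proof}
Write $N=2k+1$. There are polynomials $P,Q$ of degree at most $k$, not both zero, such that $xP(x^3)-Q(x^3)$ vanishes to order at least $N$ at $1$. Indeed, these are $2k+1$ linear conditions on $2k+2$ coefficients. Since $N>k$, neither $P$ nor $Q$ is zero. So $\phi=xP(x^3)/Q(x^3)$ is equivariant and non-constant. Let $d$ be its degree, and let $m\leq k$ be the smaller of the vanishing orders of $P$ and $Q$ at $1$. Then $d\leq3(k-m)+1$, and $\phi-\omega^j$ vanishes to order at least $N-m$ at $\omega^j$ for $j=0,1,2$. The Hurwitz formula gives
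\[
6k-3m=3(N-m-1)\leq2d-2\leq6k-6m .
\]
Hence $m=0$ and $d=3k+1$.
\end{proof}

\begin{proposition}\label{negative}
The surface $W(q_1,q_2,q_3,p)$ contains an irreducible curve of self-intersection at most $-N/3$.
\end{proposition}

\begin{proof}
Normalize $\Psi$ as in Lemma \ref{position}. Let $\wp\colon B\to\PP^1$ be the Weierstrass function, scaled so that $\wp(\beta)=1$. It satisfies $\wp(\omega z)=\omega\wp(z)$, and it is ramified at the points $\omega^j\beta$ because they have order $2$. The morphism
\[
(\wp(z_1),\wp(z_2))\colon S\longrightarrow\PP^1\times\PP^1
\]
is finite of degree $4N$ and is branched only along fibres of the two projections. The pull-back of the graph of $\phi$ is therefore a reduced curve
\[
D=\{\wp(z_2)=\phi(\wp(z_1))\}\subset S,\qquad\text{with}\quad D^2=4N(3N-1).
\]
It is invariant under $\ZZ_3$.

The function $\wp(z_2)-\omega^j$ vanishes to order $2N$ along $F_j$, by Lemma \ref{cover}. The function $\wp(z_1)-\omega^j$ vanishes to order at least $2$ at $p_j$. So $\phi(\wp(z_1))-\omega^j$ vanishes there to order at least $2N$. Hence $D$ has multiplicity at least $2N$ at each of $p_0,p_1,p_2$. Its strict transform $D'$ on the blow-up $S'$ of these three points satisfies
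\[
D'^2\leq4N(3N-1)-3(2N)^2=-4N .
\]
The quotient $S'\to S'/\ZZ_3=\Bl_p\bar Z$ is \'etale outside finitely many points. Thus $D'$ is the pull-back of a reduced curve of self-intersection at most $-4N/3$. We have $\rho(\Bl_p\bar Z)=10+3-9+1=5$. By Lemma \ref{reduced}, the surface $\Bl_p\bar Z$ contains an irreducible curve of self-intersection at most $-N/3$. We conclude by applying Lemma \ref{pullback} to \eqref{contraction}.
\end{proof}

\section{Graphs of translations in $C\times C$}

We now construct morphisms from self-products of curves onto the surfaces of Section 2. A dominant rational map would not be enough for Lemma \ref{pullback}. We need curves in $C\times C$ lying over the blown-up points, and these will be graphs of automorphisms.

\begin{lemma}\label{graphs}
Let $A$ be an abelian surface and $G\subset A$ a finite subgroup. Let $C'\subset A$ be a smooth ample curve invariant under translation by $G$. Then the difference map $\delta\colon C'\times C'\to A$, $(x,x')\mapsto x'-x$, lifts to a surjective morphism $C'\times C'\to\Bl_GA$ of degree $C'^2$.
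\end{lemma}

\begin{proof}
The first projection identifies the scheme $\delta^{-1}(a)$ with $C'\cap(C'-a)$. For general $a$ this scheme has length $C'^2$. For $a\in G$ it is all of $C'$. So $\delta^{-1}(a)$ is then the graph $\{(x,x+a)\}$ of an automorphism of $C'$, with its reduced structure. These graphs are disjoint Cartier divisors, and the universal property of the blow-up gives the lift.
\end{proof}

Fix a point $y=(\xi,\eta)\in F\setminus F[6]$. Since $\xi^3\neq1$, the Hesse cubic
\[
E_\xi\colon\ X_0^3+X_1^3+X_2^3=3\xi X_0X_1X_2
\]
is smooth. We take $(1:-1:0)$ as its origin and use three standard facts (see \cite{AD09}).
\begin{itemize}
\item The group $E_\xi[3]$ is cut out by $X_0X_1X_2=0$.
\item The map $-1$ exchanges $X_0$ and $X_1$.
\item The map $\mathrm{diag}(\omega,\omega^{-1},1)$ is the translation by a point $\tau$ of order $3$.
\end{itemize}
Consider the abelian surface
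\[
A=\{(P_1,P_2,P_3)\in E_\xi^3\mid P_1+P_2+P_3=0\}
\]
and the morphisms
\[
A\xrightarrow{\ \kappa\ }\PP^2\xrightarrow{\ \chi\ }V .
\]
Here $\kappa$ sends a triple to the coefficients $(u_0:u_1:u_2)$ of the line cutting it out on $E_\xi$, and
\[
\chi(u_0:u_1:u_2)=(u_0u_1u_2:u_0^3:u_1^3:u_2^3).
\]
The map $\kappa$ is the quotient by the permutations of the $P_i$. It is \'etale over the lines which meet $E_\xi$ in three distinct points. The map $\chi$ is the quotient by $\mathrm{diag}(\omega,\omega^{-1},1)$. It is \'etale outside the three coordinate points, which go to the singular points of $V$. In particular $\chi\circ\kappa$ is invariant under translation by $\underline\tau=(\tau,\tau,\tau)$.

\begin{lemma}\label{cardano}
The morphism $\chi\circ\kappa$ lifts to a morphism $\Bl_{A[6]}A\to W(y,-y,\epsilon_1,\epsilon_2,\epsilon_3)$ of degree $18$.
\end{lemma}

\begin{proof}
In toric terms, a singular point of $V$ is given by the positive quadrant and the lattice $\ZZ^2+\ZZ\frac13(1,2)$. The minimal resolution adds the rays through $\frac13(1,2)$ and $\frac13(2,1)$, whereas $V^\sharp$ adds only the ray through their sum $(1,1)$. Hence $V^\sharp$ is the quotient by $\ZZ_3$ of the blow-up of $\PP^2$ at the coordinate points. Let $\Sigma\subset\PP^2$ consist of the coordinate points and the fifteen points over $y,-y,\epsilon_1,\epsilon_2,\epsilon_3$. Then $\chi$ lifts to $\Bl_\Sigma\PP^2\to W(y,-y,\epsilon_1,\epsilon_2,\epsilon_3)$.

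It now suffices to show that each line parametrized by $\Sigma$ meets $E_\xi$ in three distinct points of $E_\xi[6]$. Indeed, the scheme $\kappa^{-1}(\Sigma)$ is then reduced and contained in $A[6]$, so $\kappa$ lifts to $\Bl_{A[6]}A\to\Bl_\Sigma\PP^2$.

The coordinate points and the points over the $\epsilon_k$ give the twelve lines $X_i=0$ and $\omega^iX_0+\omega^jX_1+X_2=0$. Each of them contains three distinct points of $E_\xi[3]$.

The points over $\pm y$ are the points $(u:v:-1)$ with
\[
u^3=-1\mp\eta,\qquad v^3=-1\pm\eta,\qquad uv=\xi .
\]
Since $u^3+v^3=-2$, Cardano's formula says that $a_i=\omega^iu+\omega^{-i}v$, for $i=0,1,2$, are the roots of
\[
a^3-3\xi a+2=0 .
\]
So the points $(1:1:a_i)$ lie on $E_\xi$, and they have order $2$. Their translates $(\omega^i:\omega^{-i}:a_i)$ are three distinct points of $E_\xi[6]$. They lie on the line $uX_0+vX_1-X_2=0$.
\end{proof}

\begin{proposition}\label{dominate}
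For every $y\in F\setminus F[6]$ there exist a smooth projective curve $C$ of genus $1297$ and a surjective morphism $C\times C\to W(y,-y,\epsilon_1,\epsilon_2,\epsilon_3)$ of degree $2\cdot6^5$.
\end{proposition}

\begin{proof}
Let $C_1\subset A$ be the inverse image under $\kappa$ of a general line. It is a smooth ample curve with $C_1^2=6$. Let $C'$ be its inverse image under multiplication by $6$. Then $C'$ is smooth and ample, hence connected, and it is invariant under $A[6]$. We have $2g(C')-2=C'^2=6^5$. Lemmas \ref{graphs} and \ref{cardano} give a morphism
\[
C'\times C'\longrightarrow W(y,-y,\epsilon_1,\epsilon_2,\epsilon_3)
\]
of degree $18\cdot6^5$. It is invariant under translation by $\underline\tau$ in each factor separately. So it descends to $C\times C$, where $C=C'/\langle\underline\tau\rangle$, and its degree becomes $18\cdot 6^5/9=2\cdot6^5$. The covering $C'\to C$ is \'etale, so $2g(C)-2=6^5/3$ and $g(C)=1297$.
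\end{proof}

\begin{theorem}\label{main}
For every prime $N\equiv 1\pmod 3$ there exist a smooth projective curve $C$ of genus $1297$ and an irreducible curve $\Gamma\subset C\times C$ with $\Gamma^2\leq-N/6^6$. The same holds in every genus $g\geq2593$, with the bound $-N/(4\cdot6^6)$. In particular $b(C\times C)$ is unbounded in each of these genera.
\end{theorem}

\begin{proof}
Let $y$ be the point of order $N$ chosen in Section 2. We apply Lemma \ref{geiser} twice, first with centre $y$ and then with centre $y+\epsilon_1$:
\begin{align*}
W(y,\,-y,\,\epsilon_1,\,\epsilon_2,\,\epsilon_3)
&\cong W(-y,\ 0,\ y+\epsilon_1,\ y+\epsilon_2,\ y+\epsilon_3)\\
&\cong W(\epsilon_1,\ y+\epsilon_1,\ -y+\epsilon_1,\ 2y+\epsilon_3,\ 2y+\epsilon_2).
\end{align*}
Since $N\geq7$, the centres are not in $F[\theta]$ and each list consists of distinct points. By \eqref{points}, the last surface is the blow-up of $W(q_1,q_2,q_3,p)$ at $-y+\epsilon_1$. Proposition \ref{dominate} therefore gives a surjective morphism
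\[
C\times C\longrightarrow W(q_1,q_2,q_3,p)
\]
of degree $2\cdot6^5$, with $g(C)=1297$. By Proposition \ref{negative} and Lemma \ref{pullback}, the surface $C\times C$ contains an irreducible curve $\Gamma$ with
\[
\Gamma^2\leq-\frac{N}{3\cdot2\cdot6^5}=-\frac N{6^6}.
\]

For $g\geq2593$, let $\tilde C\to C$ be a connected double covering branched at $2(g-2593)$ points. Then $\tilde C$ has genus $g$, and we apply Lemma \ref{pullback} to the morphism $\tilde C\times\tilde C\to C\times C$ of degree $4$. The last assertion holds because there are infinitely many primes $N\equiv1\pmod 3$.
\end{proof}

\begin{remark}
The examples fit into a one-parameter family. Fix the line in the proof of Proposition \ref{dominate} so that $C_1$ is smooth for one value of $\xi$. The construction then gives a smooth projective family of curves $C_\xi$ of genus $1297$ over a non-empty Zariski open subset of the $\xi$-line. This subset contains the abscissae of all but finitely many of the points $y$ used above. Hence $b(C_\xi\times C_\xi)$ is unbounded on it.
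\end{remark}

\end{document}
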